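\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ua}{u^{\rm app}}
\newcommand{\ui}{u^{\rm in}}

\begin{document}

\title{\bf Nonlinear short-wave instability of line solitons and unbounded Sobolev orbits of the 2-D hyperbolic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Transverse perturbations of the line soliton of the hyperbolic nonlinear Schr\"odinger equation grow at an exponentially small rate when their wave number $\rho$ is large. We prove that the nonlinearity does not stop this instability. There are solutions in which the unstable mode keeps growing up to the amplitude $\rho^{-a}$, for any $a>s_*=(\sqrt{17}-3)/2\approx0.56$. Consequently, on the cylinder $\R\times\T$, generic data of small mass generate global solutions whose $H^s$ norms, $s>s_*$, exceed a power of $\log t$ along a sequence of times. This includes the energy space $H^1$, and every line soliton is a limit of such data. The proof combines exponential asymptotics, nonlinear geometric optics, and a solvability estimate for the linearized equation on exponentially long time intervals.
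\end{abstract}

\section{Introduction}

Envelopes of deep-water wave trains are governed by the hyperbolic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\psi_t+\psi_{xx}-\psi_{yy}+2|\psi|^2\psi=0;
\end{equation}
see the survey \cite{SW}. Its line soliton $\psi=e^{it}Q(x)$, $Q={\rm sech}\,x$, is unstable to long transverse waves \cite{ZR}. Ablowitz and Segur \cite{AS} expected stability for short transverse waves, in agreement with experiments in narrow tanks. However, the computations of Deconinck, Pelinovsky and Carter \cite{DPC} showed that unstable eigenvalues persist as the transverse wave number $\rho$ increases.

Pelinovsky, Ruvinskaya, Kurkina and Deconinck \cite{PRKD} identified the mechanism in the limit $\rho\to\infty$. The soliton traps a mode with wave number $\rho$, and this mode grows by emitting a fast wave with wave number $-\rho$. The growth rate $\gamma$ equals $e^{-\sqrt2\pi\rho}$ up to a power of $\rho$.

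This leaves open whether so weak an instability has any significant effect on solutions of (\ref{NLS}). A mode of amplitude $z$ causes nonlinear frequency shifts of order $z^2$, which exceed $\gamma$ while $z$ is still exponentially small. The usual passage from linear to nonlinear instability \cite{Gre,RT} treats such terms as perturbations, so it cannot rule out saturation at an exponentially small amplitude. We follow the instability up to amplitudes at which the $H^1$ norm of the solution is arbitrarily large.

A second motivation is the growth of Sobolev norms. Deng, Fan and Zhao \cite{DFZ} proved that (\ref{NLS}) is globally well-posed on $\R\times\T$ for data of small mass. For higher odd powers, small solutions scatter \cite{BSTW}. For the elliptic cubic equation, unbounded orbits in norms above $H^1$ were constructed on $\R\times\T^d$, $d\ge2$, in \cite{HPTV}, and recently on $\T^2$ in \cite{Chen}. These constructions need two periodic directions. With only one, the four-wave resonances between transverse modes are trivial, and small localized solutions of the elliptic equation stay bounded \cite{HPTV}. To our knowledge, no unbounded orbit of (\ref{NLS}) on $\R\times\T$ was known. We show that such orbits are generic, already in $H^1$.

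Several of our tools have a history. Radiation beyond all orders goes back to Segur and Kruskal \cite{SK}, and it was treated rigorously for time-periodic solutions, with $x$ as the evolution variable, in \cite{GGSZ}. We compute its amplitude from a Volterra equation in Fourier space, as was done formally by Akylas and Yang \cite{AY}. Nonlinear damping and instability by radiation, with a fixed coupling constant, are studied in \cite{SoW,Cuc}. The iteration in Lemma \ref{near} is the usual one for slow manifolds \cite{Mac}. The passage from finite to unbounded growth by Baire's theorem follows Hani \cite{Hani}.

Section 2 states the results. Section 3 constructs the unstable solutions, assuming a formula for the radiation amplitude. Section 4 proves this formula and deduces the generic growth of Sobolev norms. Section 5 lists open problems.

\section{Main results}

Set
$$
\nu=\frac{\sqrt{17}-1}{2},\qquad s_*=\nu-1,\qquad \varphi=Q^\nu ,
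$$
so that $\nu(\nu+1)=4$, and define
$$
L_+=-\partial_x^2+1-6Q^2,\qquad L_-=-\partial_x^2+1-2Q^2,\qquad L_1=-\partial_x^2+\nu^2-4Q^2 .
$$
We use the following standard facts on even functions (see \cite{Wei} for $L_\pm$). The operators $L_-$ and $L_1$ are nonnegative, and $0$ is their simple isolated eigenvalue, with eigenfunctions $Q$ and $\varphi$. The operator $L_+$ is invertible, it is coercive on $Q^\perp$, and $\int QL_+^{-1}Q\,dx\neq0$.

For solutions of period $2\pi/\rho$ in $y$, we write
$$
\psi=e^{it}u(t,x,\theta),\qquad \theta=\rho y+(\rho^2+\nu^2-1)t,\qquad u=\sum_{j\in\mathbb Z}u_je^{ij\theta}.
$$
Equation (\ref{NLS}) becomes
\begin{equation}\label{eq}
\cN(u):=iu_t+u_{xx}+Ku+\cC(u)=0,\qquad \cC(u)=2|u|^2u,
\end{equation}
where $K$ multiplies $u_j$ by
$$
K_j=\rho^2j(j-1)-1-j(\nu^2-1).
$$
Thus $K_0=-1$ and $K_1=-\nu^2$, while all other modes oscillate in $x$ with the large wave numbers $k_j=\sqrt{K_j}$. We put
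\begin{equation}\label{gamma}
k=k_{-1}=\sqrt{2\rho^2+\nu^2-2},\qquad
\gamma=\frac{2\pi^2\Theta^2}{\Gamma(\nu)^2\|\varphi\|_{L^2}^2}\,k^{2\nu+1}e^{-\pi k},
\end{equation}
where
$$
\Theta=\frac12\prod_{l\ge1}\frac{(\nu_l-2)(\nu_l-6)}{\nu_l(\nu_l-4)}>0,\qquad \nu_l=(\nu+2l)(\nu+2l+1).
$$
The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $\rho$, and $o(1)$ refers to $\rho\to\infty$. In the first theorem, Sobolev norms are taken in $(x,y)$ and averaged over a period in $y$.

\begin{theorem}\label{T1}
Let $s_*<a<b$, and let $r\ge2$ be an integer. For every sufficiently large $\rho$ there are a time $T$, a function $z(t)$ with
$$
\dot z=(1+o(1))\gamma z,\qquad z(0)=\rho^{-b},\qquad z(T)=\rho^{-a},
$$
and a solution $\psi=\sum_j\psi_j(t,x)e^{ij\rho y}\in C([0,T];H^r)$ of (\ref{NLS}) such that
$$
\|\psi(0)-Q\|_{H^r}\lesssim\rho^{r-b},\qquad
\|\psi_1(t)\|_{L^2(\R)}=(1+o(1))\|\varphi\|_{L^2}\,z(t)
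$$
uniformly on $[0,T]$. In particular, $\|\psi(T)\|_{H^s}\gtrsim\rho^{s-a}$ for $0\le s\le r$.
\end{theorem}

The rate (\ref{gamma}) has the same exponential factor and the same power of $\rho$ as the rate of the even mode in \cite[Proposition 2]{PRKD}, but a different constant. Up to the normalization of $\varphi$, the formula in \cite{PRKD} corresponds to $\Theta=1/2$. This is the first term of a perturbation series in which all terms have the same order. No result of \cite{PRKD} is used below.

Let $\T_L=\R/L\mathbb Z$. By \cite[Theorems 1.1 and 1.3]{DFZ}, the free flow maps $L^2(\R\times\T_1)$ to $L^4([0,1]\times\R\times\T_1)$, and there is $\epsilon_0>0$ such that (\ref{NLS}) is globally well-posed for $\|\psi(0)\|_{L^2}<\epsilon_0$. By scaling, the same $\epsilon_0$ works on every $\R\times\T_L$. The same estimate, applied to derivatives, shows that these solutions depend continuously on their data in $H^r$ for every integer $r\geq 1$.

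\begin{theorem}\label{T2}
Let $L>0$ and $r\in\{1,2,\dots,\infty\}$. The set
$$
\mathcal B=\{\psi_0\in H^r(\R\times\T_L):\ \|\psi_0\|_{L^2}<\epsilon_0\}
$$
contains a dense $G_\delta$ set of data whose global solutions satisfy
\begin{equation}\label{growth}
\limsup_{t\to\infty}\frac{\|\psi(t)\|_{H^s}}{(\log t)^\alpha}=\infty
\end{equation}
for all real $s$ and $\alpha$ with $s_*<s\le r$ and $0\le\alpha<s-s_*$.
\end{theorem}

\begin{corollary}\label{C1}
For every $L>0$, the line soliton $Q$ is a limit in $H^\infty(\R\times\T_L)$ of data whose solutions are global and satisfy (\ref{growth}). In particular, these solutions are unbounded in $H^1$.
\end{corollary}

For the elliptic equation, conservation of energy bounds the $H^1$ norm of every solution of small mass. Theorem \ref{T2} is therefore specific to hyperbolic dispersion.

\section{Proof of Theorem \ref{T1}}

We construct an approximate solution whose error is a high power of
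$$
h=e^{-\pi k/2},
$$
first near the soliton and then far from it. We do not prove that this approximate solution is stable. Instead, we show that the linearized equation has a right inverse of norm $h^{-C}$ when no initial condition is imposed. This is enough to find an exact solution nearby.

Fix a large integer $n$, to be chosen at the end. Implicit constants may depend on $n$, but {\em a constant $C$ in an exponent of $h$ never does}. We write $O(h^{\alpha-})$ for a quantity that is $O(h^{\alpha-\epsilon})$ for every $\epsilon>0$. This notation absorbs powers of $\rho$. Let
$$
X=4nk,\qquad\mbox{so that}\quad e^{-X/2}\le h^n,
$$
and let $\zeta_l(x)=\zeta(|x|/X-l)$, where $\zeta$ is smooth, $\zeta=0$ on $(-\infty,0]$, and $\zeta=1$ on $[1,\infty)$. All solutions below are even in $x$.

\subsection{The near field}

We seek profiles depending on two real parameters $p=(m,z)$,
\begin{equation}\label{ansatz}
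U=(1+m)Q+z\varphi e^{i\theta}+w,\qquad \int w_0Q\,dx=\int w_1\varphi\,dx=0 .
\end{equation}
We also seek real frequency shifts $\delta_j=(1-j)\delta_0+j\delta_1$ and a real vector field $F=(F_m,F_z)$, which will give the evolution of $p$. The symbol $\delta$ denotes multiplication of the $j$th mode by $\delta_j$.

Let $\chi=\pi^{-1/2}e^{-x^2}*1_{[-6X,6X]}$. In any fixed horizontal strip, this entire function is bounded and equals $1+O(e^{-X^2/2})$ for $|{\rm Re}\,x|\le5X$. We solve
\begin{equation}\label{profile}
U_{xx}+KU+N=0,\qquad N=\chi\,\big(\cC(U)-\delta U+iF\cdot Y\big),
\end{equation}
where $Y$ approximates $\partial_pU$. For $j\ne0,1$ we impose the outgoing condition
\begin{equation}\label{out}
U_j=G_jN_j:=\frac{i}{2k_j}\int_\R e^{ik_j|x'|}N_j(x+x')\,dx'.
\end{equation}
Then $U_j-A_je^{ik_j|x|}\to0$ at infinity, where $A_j=i\widehat N_j(k_j)/(2k_j)$ and $\widehat f(\xi)=\int fe^{-ix\xi}dx$.

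For $0<\beta<\pi/2$ and $\ell>0$, we use functions analytic in $|{\rm Im}\,x|<\beta$, with the norm
$$
\|w\|=\|w_0\|_{L^1\cap L^\infty}+\|w_1\|_{L^1\cap L^\infty}+\rho^{1/2}\sum_{j\ne0,1}e^{\ell|j|}\|w_j\|_{L^\infty}.
$$
Each norm on the right is a supremum over horizontal lines, and $\bar w$ is continued analytically from the real line.

We write $m=\mu z\rho^{-1/2}$ and $z=e^\lambda$. Let $\cD$ be the set
$$
|\mu|\le1,\qquad -b\log\rho-3\le\lambda\le-a\log\rho+3,
$$
and let $\cD_c$ be its complex neighborhood of radius one in $(\mu,\lambda)$. For complex parameters, $U$ and $\bar U$ are treated as independent unknowns and the conjugate equations are added. Our upper bounds use only absolute values, so they hold for this system as well. Since $a>1/2$, we have $|z|\ll\rho^{-1/2}$.

\begin{lemma}\label{near}
For large $\rho$, problem (\ref{ansatz})--(\ref{out}) has a solution that is analytic on $\cD_c$. For any fixed $\beta$ and $\ell$, and for large $\rho$, it satisfies
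\begin{gather}
\|w\|\lesssim|z|\rho^{-1/2},\qquad |\delta_0|+|\delta_1|\lesssim\rho^{-1},\qquad |A_j|\lesssim e^{-\beta k_j-\ell|j|},\label{b1}\\
F=O(h^{2-}),\qquad \|Y-\partial_pU\|\lesssim h^n .\label{b2}
\end{gather}
Moreover, up to errors $o(|F_m|+|zF_z|)$,
\begin{equation}\label{flux}
2F_m+\|\varphi\|_{L^2}^2zF_z=-2\sum_{j\ne0,1}k_j|A_j|^2,\qquad
\|\varphi\|_{L^2}^2zF_z=-2\sum_{j\ne0,1}jk_j|A_j|^2 .
\end{equation}
\end{lemma}

\begin{proof}
First prescribe $Y=(Q,\varphi e^{i\theta})+Y'$, where $\|Y'\|\lesssim1$ and $Y'$ satisfies the orthogonality conditions in (\ref{ansatz}). The equations are
\begin{align*}
L_+{\rm Re}\,w_0+iL_-{\rm Im}\,w_0+\delta_0Q-i\chi F\cdot Y_0&=R_0,\\
L_1w_1+z\delta_1\varphi-i\chi F\cdot Y_1&=R_1,\\
w_j-iG_j(\chi F\cdot Y_j)&=G_j\big(\chi\,\cC(U)_j-\chi\delta_jw_j\big),\qquad j\ne0,1 .
\end{align*}
Up to $O(e^{-X})$ and terms at least quadratic in $U-Q$,
$$
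R_0=-mL_+Q-\chi\delta_0(mQ+w_0),\qquad R_1=2Q^2\bar w_{-1}-\chi\delta_1w_1 .
$$

The left side, as a linear map of $\Xi=(w,\delta_0,z\delta_1,F)$, has a uniformly bounded inverse. Indeed, the imaginary parts of the first two equations, tested against $Q$ and $\varphi$, determine $F$. The facts on $L_\pm$ and $L_1$ then determine the other unknowns. These facts apply in the strip by the Fredholm alternative, since $(1-\partial_x^2)^{-1}Q^2$ is compact there.

We have $\|G_j\|_{L^1\to L^\infty}\lesssim(\rho|j|)^{-1}$ and $\|\chi\|_{L^1}\lesssim\rho$. Hence the right side is $O(|z|\rho^{-1/2})$ at $\Xi=0$, and its Lipschitz constant is $O(\rho^{-1/2})$ on balls of radius $O(|z|\rho^{-1/2})$. The contraction principle gives a solution with $\|\Xi\|\lesssim|z|\rho^{-1/2}\ll\rho^{-1}$. By uniqueness, it does not depend on $\beta$ or $\ell$.

Every term of $R_1$ either contains a mode $j\ne0,1$, which is $O(|z|/\rho)$, or is bounded by $|z|(|m|+|z|^2+\|w\|)+|\delta_1|\|w\|\lesssim|z|/\rho$. Testing the second equation against $\varphi$ therefore gives $\delta_1=O(\rho^{-1})$. The bound on $A_j$ follows by shifting the contour in $\widehat N_j$.

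Multiply the $j$th equation of (\ref{profile}) by $\bar U_j$ or by $j\bar U_j$, sum, integrate, and take imaginary parts. The terms $\cC(U)$ and $\delta U$ drop out. The orthogonality conditions and the bound $\|Y'\|\|w\|=o(|z|)$ give (\ref{flux}). Since $\beta<\pi/2$ is arbitrary, $F=O(h^{2-})$.

Finally, start from $Y'=0$ on a larger complex neighborhood of $\cD$, and replace $Y$ by $\partial_pU$ repeatedly. Cauchy's estimates give
\begin{equation}\label{dw}
\|\partial_mw\|\lesssim1,\qquad\|\partial_zw\|\lesssim\rho^{-1/2},
\end{equation}
so each new $Y$ is admissible. A change $\Delta Y$ changes $\Xi$ by $O(|F|\|\Delta Y\|)$. Each step therefore gains a factor $O(h^{2-})$, and $n$ steps give (\ref{b2}).
\end{proof}

Only the modes in $J=\{-2,-1,2,3\}$ carry appreciable radiation. Let $\kappa_j=\sqrt{K_j-\delta_j}$.

\begin{lemma}\label{tail}
For $X\le x\le5X$,
$$
U=\sum_{j\in J}\tilde A_je^{i\kappa_jx+ij\theta}+O(h^{\sqrt6-}),\qquad \tilde A_j=(1+o(1))A_j .
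$$
The remainder is measured in the norm $|f|_\ell=\sum_je^{\ell|j|}|f_j|$, and its derivatives in $x$ and $p$ obey the same bound.
\end{lemma}

\begin{proof}
For $j\ne0,1$ we have
$$
U_j=A_je^{ik_jx}+k_j^{-1}\int_x^\infty\sin(k_j(x-x'))N_j(x')\,dx',
$$
and for $j=0,1$ we have $|U_j|\le e^{-|x|}*|N_j|$. Let
$$
\epsilon=h+\sum_je^{\ell|j|}|A_j|,\qquad M=\sup_{x\ge0}\frac{|U(x)|_\ell}{e^{-x/2}+\epsilon}.
$$
The coefficient $|U|_\ell^2$ is small outside a fixed interval, and $\int\chi|U|^2_\ell\,dx\lesssim1$. The two formulas therefore give $M\le C+M/2$. Thus $U=O(h^{1-})$ for $x\ge X/2$. By Cauchy's estimates and (\ref{b2}), the same is true of $Y$. Hence
$$
\partial_x^2U_j+(K_j-\chi\delta_j)U_j=\chi\,O(h^{3-}),\qquad x\ge X/2 .
$$
For $x\ge X$ it follows that $U_0,U_1=O(h^{3-})$ and $U_j=A_jf_j+O(h^{3-})$, where $f_j\sim e^{ik_jx}$ is the Jost solution of the homogeneous equation. If $j\notin J\cup\{0,1\}$, then $k_j\ge(\sqrt6-o(1))k$, and (\ref{b1}) applies.

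Let $j\in J$. The Volterra equation on horizontal lines gives $f_j=e^{ik_jx}(1+o(1))$ and $f_j'=ik_je^{ik_jx}(1+o(1))$ for $|{\rm Im}\,x|\le4$. For $|{\rm Re}\,x|\le5X$, the function $f_j$ is a combination of $e^{\pm i\kappa_jx}$ up to $O(e^{-X^2/4})$. Evaluation at $x=4i$ shows that the two coefficients are $1+o(1)$ and $O(h^5)$. The bounds on derivatives follow from the equation and Cauchy's estimates.
\end{proof}

The next statement is proved in Section 4, using only Lemma \ref{near}.

\begin{proposition}\label{stokes}
On $\cD_c$ we have $|A_{-1}|+|A_2|\lesssim|z|k^\nu h$. Uniformly on $\cD$,
$$
A_{-1}=\Big(\frac{i\pi\Theta}{\Gamma(\nu)}+o(1)\Big)zk^\nu h,\qquad A_2=o(zk^\nu h).
$$
\end{proposition}

By (\ref{flux}), we obtain $F_z=(1+o(1))\gamma z$ on $\cD$, and $|F_m|+|zF_z|\lesssim\gamma|z|^2$ on $\cD_c$. Let $\dot p=F(p)$ with $p(0)=(0,\rho^{-b})$, and define $T$ by $z(T)=\rho^{-a}$. Then $\gamma T\sim(b-a)\log\rho$ and $|m|\lesssim z^2$, so $p(t)\in\cD$ on
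$$
I=[-2/\gamma,\,T+2/\gamma].
$$
In the coordinates $(\mu,\lambda)$, the field $F$ is $O(\gamma)$ on $\cD_c$. Hence all its derivatives are $O(\gamma)$ on $\cD$. In particular, $\dot\delta_0$ and $\dot\delta_1$ are $O(\gamma/\rho)$. Define
$$
\ui_j=e^{i\vartheta_j(t)}U_j(p(t)),\qquad\vartheta_j(t)=\int_0^t\delta_j\,dt'.
$$
Then $\cN(\ui)=O(h^n)$ for $|x|\le5X$, together with its spatial derivatives. The maximal amplitude $\bar A=\max_I|A_{-1}|$ satisfies
\begin{equation}\label{small}
\rho T\bar A^2\lesssim\rho^{-2a}\log\rho=o(1).
\end{equation}

\subsection{The far field}

Call a function {\em slow of size $h^\alpha$} if its derivatives of each order $l\ge0$ are $O(h^{\alpha+2l-})$. Choose cutoffs $\eta(t)$ and $\tilde\eta(t)$ that vary on the scale $1/\gamma$, with $\eta=1$ on $[0,T]$ and ${\rm supp}\,\eta\subset[-1/\gamma,T+1/\gamma]$. We take $\tilde\eta$ supported inside $I$ and equal to one within distance $1/(2\gamma)$ of ${\rm supp}\,\eta$.

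For $j\in J$, $x\ge0$ and $t\in I$, solve the eikonal and transport equations
\begin{gather*}
\partial_t\phi_j+(\partial_x\phi_j)^2=K_j,\\
i\big(\partial_t+2(\partial_x\phi_j)\partial_x+\partial_x^2\phi_j\big)B_j+2\Big(2\sum_{l\in J}|B_l|^2-|B_j|^2\Big)B_j=0,
\end{gather*}
with $\phi_j=\vartheta_j$ and $B_j=\tilde\eta\tilde A_j$ at $x=0$. The rays are $x=2\kappa_j(t_0)(t-t_0)$. On them, $\partial_t\phi_j=\delta_j(t_0)$ and $\partial_x\phi_j=\kappa_j(t_0)$. They do not cross, because $T|\dot\kappa_j|=o(1)$.

The moduli $|B_j|$ solve linear transport equations, and the arguments are then found by integration. We extend $B_j$ by zero beyond the first ray. Each $B_j$ is slow of size $h$, satisfies $|B_j|\lesssim\bar A$, and is supported in $x\lesssim\rho T$.

Insert $\sum_{j\in J}B_je^{i\phi_j+ij\theta}$ into (\ref{eq}). The cubic terms that remain are
$$
2B_{j_1}\bar B_{j_2}B_{j_3}e^{i\Phi+il\theta},\qquad \Phi=\phi_{j_1}-\phi_{j_2}+\phi_{j_3},\quad l=j_1-j_2+j_3,\quad j_2\ne j_1,j_3 .
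$$
They are nonresonant, in the sense that $|\Phi_t+\Phi_x^2-K_l|\gtrsim\rho^2$. To see this, note that $\partial_x\phi_j/\rho\to\sqrt{j(j-1)}\in\{\sqrt2,\sqrt6\}$. If the limit for $j_2$ differs from those for $j_1$ and $j_3$, then $\Phi_x^2/\rho^2$ has an irrational limit. Otherwise we may assume $j_2=1-j_1$, and the limit is $j_3(j_3-1)$. This equals $l(l-1)$ only if $l=j_3$ or $l=1-j_3$, that is, only if $j_2=j_1$ or $j_2=j_3$.

We divide each of these terms by $\Phi_t+\Phi_x^2-K_l$, add them to the sum, and call the result $W$. Then $\cN(W)$ is a finite sum of oscillations whose amplitudes are slow of size $h^5$. By Lemma \ref{tail}, $W-\ui=O(h^{\sqrt6-})$ for $X\le x\le5X$ and $t\in{\rm supp}\,\eta$. Extend $W$ evenly and set
$$
u^0=(1-\zeta_4)\ui+\zeta_4W,\qquad \cN(u^0)=(1-\zeta_4)\cN(\ui)+\mathcal R .
$$
The remainder $\mathcal R$ is supported in $|x|\ge4X$.

We remove $\mathcal R$ by solving (\ref{eq}) as an evolution equation in $x$. This is possible because $\mathcal R$ is concentrated at low time frequencies $\tau$. For functions of $(t,\theta)$, define
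$$
\|f\|_\cH=\sum_je^{|j|}\,\|\Omega(-i\partial_t)f_j\|_{L^2(\R)},\qquad \Omega(\tau)=\langle\tau\rangle\,h^{-2n\min(|\tau|,1)} .
$$
The space $\cH$ is an algebra, uniformly in $\rho$.

Suppose that $B(t)$ is slow and supported in $I$, and that $\dot\phi$ is slow with $|\dot\phi|\le\Lambda/\rho$. Then, up to errors $O(h^\infty)$,
\begin{equation}\label{mult}
\|Be^{i\phi}\|_\cH\lesssim e^{O(\Lambda)}\|B\|_{L^2},\qquad
\|Be^{i\phi}\|_{\cH\to\cH}\lesssim e^{O(\Lambda)}\|B\|_{L^\infty}.
\end{equation}
Indeed, integration by parts shows that the Fourier transform of $Be^{i\phi}$ is $O(h^\infty\langle\tau\rangle^{-\infty})$ for $|\tau|>(\Lambda+1)/\rho$. Also, $\log\Omega$ varies by $O(1)$ on intervals of length $1/\rho$, and a decomposition into such intervals gives (\ref{mult}). For the $j$th mode of $\ui$ we have $\Lambda\lesssim\langle j\rangle$, and the factor $e^{O(\Lambda)}$ is absorbed by taking $\ell$ large.

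Let $\Pi$ be the projection onto $|\tau|\le1/2$. After a Fourier transform in $t$, define an operator $\cG$ by
$$
(\cG f)_j=\int_{-\infty}^x\frac{\sin\kappa(x-x')}{\kappa}\,\Pi f_j(x')\,dx',\qquad\kappa^2=K_j-\tau,\quad j\ne0,1,
$$
$$
(\cG f)_j=-\int_\R\frac{e^{-\kappa|x-x'|}}{2\kappa}\,\Pi f_j(x')\,dx',\qquad\kappa^2=\tau-K_j\ge\tfrac12,\quad j=0,1 .
$$
Then $(i\partial_t+\partial_x^2+K)\cG=\Pi$. Let $\varpi(x)=e^{(4X-x)_+/2}$. For $f$ supported in $x\ge X$, set $\|f\|_\cF=\int\varpi\|f\|_\cH\,dx$. We claim that
\begin{equation}\label{G}
\sup_x\varpi\|\cG f\|_\cH\lesssim\|f\|_\cF,\qquad\|\eta\cG f\|_{L^2_x\cH}\lesssim T^{1/2}\|f\|_\cF .
\end{equation}
The first bound is immediate, and so is the second for $j=0,1$. For the other modes, apply Minkowski's inequality in $x'$, change variables from $\tau$ to $\kappa$, and use Plancherel's theorem in $x$ together with $\|\eta e^{i\tau t}\|_\cH\lesssim T^{1/2}\Omega(\tau)$.

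Define
$$
\cT(f)=1_{x>0}\,\zeta_1\eta^3\big(\cC(u^0+\cG f)-\cC(u^0)\big).
$$
On the ball $\|f\|_\cF\le h^{1.4}$, estimates (\ref{small})--(\ref{G}) give
\begin{equation}\label{Tprime}
\|\cT'(f)\|_{\cF\to\cF}\lesssim\int_X^\infty\big(\|\eta u^0\|_{\cH\to\cH}^2+\|\eta\cG f\|_\cH^2\big)dx=o(1).
\end{equation}
By (\ref{mult}),
$$
\|1_{x>0}\eta^3\mathcal R\|_\cF=O(h^{\sqrt6-1-})+O(h^{2-})\ll h^{1.4}.
$$
Hence the equation $f+\cT(f)=-1_{x>0}\eta^3\mathcal R$ has a solution in this ball. Differentiating the equation and using (\ref{Tprime}), we find that all $x$-derivatives of $f$ are also $O(h^{1.4})$ in $\cF$. Set $g=\cG f$ and
$$
\ua(x)=u^0(x)+g(x)+g(-x).
$$

On $[0,T]$, the residual of $\ua$ consists of $(1-\zeta_4)\cN(\ui)$, of $(\Pi-1)f(\pm x)$, and of terms that contain values of $g$ on $x\le2X$. Since $\Omega\ge h^{-n}$ for $|\tau|\ge1/2$ and $\varpi\ge h^{-n}$ for $x\le3X$, we obtain
\begin{equation}\label{res}
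\|\cN(\ua)\|_{L^2(0,T;H^r)}\lesssim h^{n-C}.
\end{equation}
For $-1\le t\le T+1$, all spatial derivatives of $\ua$ are $O(h^{0-})$, and
\begin{align}
&\ua=\ui+O(h^n)\ \mbox{ in }C^1&&\mbox{for }|x|\le3X,\label{p1}\\
&|\ua|+|\ua_t|+|\ua_\theta|+\rho^{-1}|\ua_x|\lesssim\bar A&&\mbox{for }|x|\ge X.\label{p2}
\end{align}

\subsection{The linearized equation}

Let
$$
P=i\partial_t+\partial_x^2+K+\cV,\qquad\cV v=4|\ua|^2v+2(\ua)^2\bar v .
$$
This real-linear operator is symmetric for $\langle f,v\rangle={\rm Re}\int f\bar v\,dt\,dx\,\frac{d\theta}{2\pi}$. In this subsection, Sobolev norms refer to $(x,\theta)$. We first construct test functions associated with the four directions
$$
e_1=iU,\qquad e_2=z^{-1}\partial_\theta U,\qquad e_3=\partial_zU,\qquad e_4=\partial_mU .
$$

\begin{lemma}\label{test}
Let $\sigma\in L^2(\R)$ be real, with spectrum in $|\tau|\le1/n$ and $\|\sigma\|_{L^2}=1$. For each $l\in\{1,2,3,4\}$ there is a function $Z$ such that, in $L^2((0,T)\times\R\times\T)$,
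$$
\|Z\|\lesssim h^{-C},\qquad\|PZ-i\sigma(1-\zeta_4)e^{i\vartheta}e_l\|\lesssim h^{n-C}.
$$
\end{lemma}

\begin{proof}
Write ${\bf p}=(\vartheta_0,\vartheta_1,m,z)$, ${\bf F}=(\delta_0,\delta_1,F)$, and $\mathcal U({\bf p})=e^{i\vartheta}U$. For any curve ${\bf p}(t)$ and for $|x|\le5X$,
$$
\cN(\mathcal U)=i\,\partial_{\bf p}\mathcal U\cdot(\dot{\bf p}-{\bf F})+O(h^n),
$$
where the error is analytic in ${\bf p}$. We linearize this identity at our trajectory.

The system $\dot{\bf y}={\bf F}'{\bf y}$ is triangular, and its block in the coordinates $(\mu,\lambda)$ has coefficients $O(\gamma)$. Since $\gamma T\lesssim\log\rho$, its fundamental matrix and the inverse of that matrix are slow of size $h^{-2}$. Write $e^{i\vartheta}e_l=\partial_{\bf p}\mathcal U\cdot{\bf e}_l$, and solve
$$
\dot{\bf y}={\bf F}'{\bf y}+\eta\sigma{\bf e}_l,\qquad{\bf y}(0)=0 .
$$
We have $\|\sigma\|_\cH\lesssim h^{-2}$. Variation of constants and (\ref{mult}) give $\|\tilde\eta{\bf y}\|_\cH\lesssim h^{-C}$. Here the primitive is estimated by splitting it at $|\tau|\sim1/\rho$.

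Let $Z^0=(1-\zeta_4)\partial_{\bf p}\mathcal U\cdot{\bf y}$. On $[0,T]$,
$$
PZ^0=i\sigma(1-\zeta_4)e^{i\vartheta}e_l+\mathcal R_1+O(h^{n-C}),
$$
where
$$
\mathcal R_1=-[\partial_x^2,\zeta_4]\,\partial_{\bf p}\mathcal U\cdot{\bf y}+\zeta_1\big(\cC'(\ua)-\cC'(\ui)\big)Z^0 .
$$
By (\ref{mult}) and (\ref{G}), $\|1_{x>0}\eta^3\mathcal R_1\|_\cF\lesssim h^{-C}$. By (\ref{Tprime}), we can solve $f_1+\cT'(f)f_1=-1_{x>0}\eta^3\mathcal R_1$. The function $Z=Z^0+\cG f_1(x)+\cG f_1(-x)$ satisfies both bounds, by (\ref{G}) and the argument that gave (\ref{res}).
\end{proof}

The following estimate replaces a stability analysis of $\ua$.

\begin{lemma}\label{apriori}
There is a constant $C_0$, independent of $n$, such that for large $n$ and large $\rho$ every even $v\in C_c^\infty((0,T)\times\R\times\T)$ satisfies
$$
\|v\|_{L^2H^1}\le h^{-C_0}\|Pv\|_{L^2H^1}.
$$
\end{lemma}

\begin{proof}
Take $C_0$ and $n$ larger than $C+3$, with $C$ from Lemma \ref{test}. Suppose that $\|v\|_{L^2H^1}=1$ and $\|Pv\|_{L^2H^1}\le h^{C_0}$ along a sequence $\rho\to\infty$. Below, $\|\cdot\|$ is the space-time $L^2$ norm.

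Multiply $v_j$ by $e^{-i\vartheta_j}$. This is a phase rotation combined with a translation in $\theta$. It turns $P$ into $i\partial_t-H(t)$, where $H=-\partial_x^2-K+\delta-\cV$. In this frame, $\cV$ converges uniformly to $v\mapsto4Q^2v+2Q^2\bar v$. We have $\dot\delta_0,\dot\delta_1=O(\gamma/\rho)$ and $\partial_tU=O(\gamma z)$. Together with (\ref{small}), (\ref{p1}) and (\ref{p2}), this gives
\begin{equation}\label{Hdot}
T\sup_t\|\dot H\|_{H^1\to L^2}=o(1).
\end{equation}
For functions with compact support in time, integration by parts gives
\begin{equation}\label{id}
\langle iv_t,v\rangle=\langle Pv,2tv_t+v\rangle-\langle t\dot Hv,v\rangle .
\end{equation}

{\em Step 1: the modes $j\ne0,1$.} Since $\|v_t\|_{L^2H^{-1}}\lesssim\rho^2$, identity (\ref{id}) gives $\langle iv_t,v\rangle=o(1)$. Hence $\langle Hv,v\rangle=o(1)$. It follows that $\sum_{j\ne0,1}K_j\|v_j\|^2\lesssim1$, that is,
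\begin{equation}\label{high}
\sum_{j\ne0,1}j^2\|v_j\|^2\lesssim\rho^{-2}.
\end{equation}

{\em Step 2: the modes $j=0,1$.} By (\ref{high}), the pair ${\bf v}=(v_0,v_1)$ satisfies
\begin{equation}\label{lim}
i{\bf v}_t=H_0{\bf v}+o(1)\ \mbox{ in }L^2,\qquad H_0{\bf v}=(L_+{\rm Re}\,v_0+iL_-{\rm Im}\,v_0,\ L_1v_1).
\end{equation}
Define real functions $c_l(t)$ by
$$
c_1+ic_4=\int v_0Q\,dx,\qquad c_2+ic_3=\int v_1\varphi\,dx.
$$
Pairing $v$ with the functions of Lemma \ref{test} gives
\begin{equation}\label{pair}
\langle v,i\sigma(1-\zeta_4)e_l\rangle=o(1),
\end{equation}
uniformly in $\sigma$. By (\ref{b1}) and (\ref{dw}), the functions $(1-\zeta_4)e_l$, $l=1,2,3$, converge in $L^2(\R\times\T)$ to $iQ$, $i\varphi e^{i\theta}$ and $\varphi e^{i\theta}$. Hence the parts of $c_1,c_2,c_3$ with $|\tau|\le1/n$ are $o(1)$ in $L^2$. By (\ref{lim}), $\dot c_1,\dot c_2,\dot c_3$ are also $o(1)$ in $L^2$. Therefore $c_1,c_2,c_3=o(1)$ in $L^2$.

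Let $v^\epsilon$ be a mollification of $v$ in time, with a kernel supported in $[-\epsilon,\epsilon]$ and $\epsilon<1$ fixed. By (\ref{Hdot}), $T\|Pv^\epsilon\|=o(1)$. Also $\|v_t^\epsilon\|\lesssim\epsilon^{-1}$, so (\ref{id}) gives $\langle iv^\epsilon_t,v^\epsilon\rangle=o(1)$. By (\ref{high}) and (\ref{lim}),
$$
\langle H_0{\bf v}^\epsilon,{\bf v}^\epsilon\rangle=o(1).
$$
Coercivity of $L_\pm$ and $L_1$ now gives ${\bf v}^\epsilon=(ic_4^\epsilon Q/2,0)+o(1)$. Since ${\bf v}$ is bounded in $L^2H^1$ and ${\bf v}_t$ in $L^2H^{-1}$, we have $\|{\bf v}-{\bf v}^\epsilon\|\lesssim\epsilon^{1/2}$. As $\epsilon$ is arbitrary,
$$
v=ic_4Q/2+o(1)\quad\mbox{in }L^2.
$$
Then (\ref{lim}) gives $\dot c_4=o(1)$. The function $(1-\zeta_4)e_4$ is bounded in $L^2(\R\times\T)$, and $\int(e_4)_0Q\,dx=2$. So (\ref{pair}) with $l=4$ controls the low frequencies of $c_4$. We conclude that $\|v\|=o(1)$. With (\ref{high}), this also gives $\|v_\theta\|=o(1)$.

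{\em Step 3: the derivative $v_x$.} Remove $K_j-\delta_j$ by a phase in each mode. The equation becomes
$$
(i\partial_t+\partial_x^2)v=f^{(1)}+f^{(2)},\qquad f^{(1)}=-(1-\zeta_1)\cV v,\quad f^{(2)}=Pv-\zeta_1\cV v .
$$
By (\ref{b1}), $\|\langle x\rangle f^{(1)}\|\lesssim\|v\|=o(1)$. By (\ref{small}) and (\ref{p2}), $T\|\partial_xf^{(2)}\|=o(1)$. Define
$$
V(t,s)=\int_0^\infty e^{is\xi^2}\zeta(\xi-1)\,\xi^{1/2}\,\widehat v(t,\xi)\,d(\xi^2),
$$
and define $V^{(1)}$ and $V^{(2)}$ in the same way from $f^{(1)}$ and $f^{(2)}$. Then $i(\partial_t+\partial_s)V=V^{(1)}+V^{(2)}$. Plancherel's theorem and evenness give
$$
\|v_x\|\lesssim\|V\|+\|v\|,\qquad\|sV^{(1)}\|\lesssim\|\langle x\rangle f^{(1)}\|,\qquad\|V^{(2)}\|\lesssim\|\partial_xf^{(2)}\| .
$$
On each characteristic, $V$ is supported in an $s$-interval of length $T$. Let $s_0$ be the point of this interval closest to $0$, so that $|s-s_0|\le\min(|s|,T)$ there. Hardy's inequality $\|V\|\le2\|(s-s_0)V'\|$ along characteristics gives
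$$
\|V\|\le2\|sV^{(1)}\|+2T\|V^{(2)}\|=o(1).
$$
Thus $\|v\|_{L^2H^1}=o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{apriori} and duality, $P$ has a real-linear right inverse $S$ on even functions in $L^2(0,T;H^{-1})$, with norm at most $h^{-C_0}$. We first improve its regularity.

Let $\Lambda_0=h^{-C_0-1}$. Let $1=\sum\Delta_\Lambda$, $\Lambda=\Lambda_0,2\Lambda_0,\dots$, be a Littlewood--Paley decomposition in $(x,\theta)$ whose first block contains all frequencies below $\Lambda_0$. Let $\tilde\Delta_\Lambda$ be slightly wider multipliers with $\tilde\Delta_\Lambda\Delta_\Lambda=\Delta_\Lambda$. All symbols are real and even. Then
$$
S_1=\sum_\Lambda\tilde\Delta_\Lambda S\Delta_\Lambda\qquad\mbox{satisfies}\qquad PS_1=1+\sum_\Lambda[\cV,\tilde\Delta_\Lambda]S\Delta_\Lambda .
$$
In the norm $\|\langle D/\Lambda_0\rangle^{r+1}f\|_{L^2H^{-1}}$, the operator $S_1$ is $O(h^{-C_0})$ by almost orthogonality. Each commutator gains a factor $\Lambda^{-1}O(h^{0-})$, so the last sum is $O(h^{1-})$.

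A Neumann series gives a right inverse $S_2$ of $P$ on $L^2H^r$, with norm $O(h^{-C})$. Here $C$ depends on $r$ but not on $n$. By Duhamel's formula for the free group, $S_2$ maps $L^2H^r$ to $C([0,T];H^r)$ with a bound of the same form.

The function $u=\ua+v$ solves (\ref{eq}) if
$$
v=-S_2\big(\cN(\ua)+\cC(\ua+v)-\cC(\ua)-\cV v\big).
$$
The space $H^r$ is an algebra. In view of (\ref{res}), we can therefore fix $n$ so large that this map is a contraction on the ball of radius $h^{n/2}$ in $C([0,T];H^r)$.

It remains to check the two estimates. The corrections $v$ and $g$ are $O(h^{0.4-})$ in $C([0,T];H^r)$, by (\ref{G}). At $t=0$, the near field differs from $Q$ by $O(\rho^{-b})$. At the same time, $W$ has squared amplitude $O(\gamma\rho^{-2b-1})$ on a set of length $O(\rho/\gamma)$, so its $L^2$ norm is $O(\rho^{-b})$. Each derivative in $x$ or $y$ costs at most a factor $O(\rho)$. Hence $\|\psi(0)-Q\|_{H^r}\lesssim\rho^{r-b}$.

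Finally, the mode $j=1$ of $W$ is $O(h^{2-})$ in $L^2$. Therefore $u_1=e^{i\vartheta_1}z\varphi+O(z\rho^{-1/2})$ in $L^2$, uniformly on $[0,T]$.
\end{proof}

\section{Proofs of Proposition \ref{stokes} and Theorem \ref{T2}}

Let $E(\xi)=e^{-\pi|\xi|/2}$. We use the classical formula
$$
\widehat{Q^\alpha}(\xi)=\frac{2^{\alpha-1}}{\Gamma(\alpha)}\Big|\Gamma\Big(\frac{\alpha+i\xi}2\Big)\Big|^2\sim\frac{2\pi}{\Gamma(\alpha)}|\xi|^{\alpha-1}E(\xi),\qquad|\xi|\to\infty .
$$
Multiplication by $Q^2$ corresponds to convolution with the kernel
\begin{equation}\label{kernel}
\mathcal K(\xi)=\frac{\xi}{2\sinh(\pi\xi/2)},\qquad \mathcal K(\xi)e^{\pi\xi/2}=\xi_++O(e^{-|\xi|}).
\end{equation}
Set $\varepsilon=|z|k^{\nu-1}$. Since $a>s_*$, this parameter is bounded by a negative power of $\rho$. Fix $q=1.05$, and note that
$$
q<\nu-\frac12<2\nu-2,\qquad\frac6{(q+1)(q+2)}<0.96 .
$$

\begin{proof}[Proof of Proposition \ref{stokes}]
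Let $v=U-Q-z\varphi e^{i\theta}$. Then
$$
(\xi^2-K_j)\widehat v_j=\widehat f_j,\qquad f=N-2Q^3-4zQ^2\varphi e^{i\theta},
$$
with the outgoing prescription at $\xi=\pm k_j$. All these transforms are even. Shifting contours in Lemma \ref{near} gives, for every $\beta<\pi/2$,
\begin{equation}\label{crude}
\sum_j\big(|\widehat f_j|+|\partial_\xi\widehat f_j|\big)\lesssim\rho\,e^{-\beta|\xi|}.
\end{equation}

{\em Step 1: a sharp upper bound.} Let $d(\xi)=\min_j|\xi^2-K_j|$. Then $d=\langle\xi\rangle^2$ on $[0,k/2]$, and $d\gtrsim k(k-\xi)$ on $[k/2,k-1]$. On $[0,3k/2]$, the only zeros of $d$ are $k$ and $k_2=k+O(1/k)$, and $d/|\xi^2-K_j|\lesssim\langle j\rangle^{-1}$. The last bound absorbs the growth of $\delta_j$ in $j$.

Let $\Lambda$ and $\xi_0$ be large constants. For $\xi_0\le R\le k-1$, define
$$
\omega(\xi)=\varepsilon k^{-q}\langle\xi\rangle^{q+2}e^{\Lambda\xi/k}E(\xi),\qquad
M(R)=\sup_{0\le\xi\le3k/2}\frac{d(\xi)\sum_j|\widehat v_j(\xi)|}{\omega(\min(\xi,R))}.
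$$
The weight $\omega$ decreases for $\xi\ge\xi_0$, and $M$ is continuous in $R$. By Lemma \ref{near}, the numerator is $O(|z|\rho^{-1/2})=o(\varepsilon k^{-q})$. Thus $M(\xi_0)=o(1)$, and the range $\xi\le\xi_0$ contributes $o(1)$ for every $R$.

Split $v=v^\flat+v^\sharp$, where $v^\flat$ contains the frequencies $|\xi|\le R$. We estimate the contribution of each term of $f$ to $M=M(R)$, for $\xi\ge\xi_0$.

(i) {\em Terms containing $v^\sharp$.} Fix a small $\epsilon>0$. Remove from $[R,3k/2]$ the $h^\epsilon$-neighborhoods of $k$ and $k_2$. The integral of $1/d$ over the rest is $O(R^{-1}+\epsilon)$. Within these neighborhoods, the poles contribute $O(M\omega(R)/k)$ to $v^\sharp$. By (\ref{crude}), the remaining parts of the neighborhoods, including the principal values, and the frequencies above $3k/2$ contribute $\langle x\rangle O(h^{1+\epsilon-})$. Hence
$$
\sum_j|v_j^\sharp(x)|\lesssim(R^{-1}+\epsilon)M\omega(R)+\langle x\rangle\,O(h^{1+\epsilon-}).
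$$
Now $\int\chi(|U|^2_\ell+\rho^{-1})\,dx\lesssim1$ and $X\omega(R)^2=o(1)$. Estimating in $L^1(dx)$, we find that these terms contribute at most
$$
C(R^{-1}+\epsilon)M+o(1)(1+M)^3.
$$

(ii) {\em The terms $4Q^2v^\flat+2Q^2\bar v^\flat$.} Here $\chi$ can be removed with a relative error $O(e^{-X})$. For $\xi_0\le\xi\le R$, formula (\ref{kernel}) bounds the contribution by
$$
\frac{CM}{\xi_0}+6M\int_0^\xi\frac{\xi-\xi'}{d(\xi')}\,\frac{\langle\xi'\rangle^{q+2}}{\langle\xi\rangle^{q+2}}\,e^{-\Lambda(\xi-\xi')/k}\,d\xi'
\le\Big(0.96+\frac C{\xi_0}+\frac C\Lambda\Big)M .
$$
The part $\xi'\le k/2$ gives the constant $6/((q+1)(q+2))$. On the part $\xi'>k/2$ we used $(\xi-\xi')/d(\xi')\lesssim1/k$. For $\xi\ge R$, the bound at $\xi=R$ applies, because $\mathcal K$ decreases on $[0,\infty)$.

(iii) {\em Terms at least quadratic in $z\varphi e^{i\theta}+v^\flat$.} We have $|\widehat Q|\lesssim E$ and
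$$
|z\widehat\varphi|+\sum_j|\widehat{v_j^\flat}|\lesssim(1+M)\,\varepsilon\Big(\frac{\langle\xi\rangle}k\Big)^{\nu-1}\Big(1+\frac{k\,1_{|\xi|\le k-1}}{k-|\xi|}\Big)E .
$$
If $\xi_1+\xi_2+\xi_3=\xi\ge0$, then $\prod E(\xi_i)=E(\xi)e^{-\pi\sum(\xi_i)_-}$. The smallest $\xi_i$ is at most $\xi/3$, so it stays away from the peak at $k$. We integrate in the other two variables, at a cost of $\langle\xi\rangle\log k$ each. The cutoff costs $\|e^{2|\xi|}\widehat\chi\|_{L^1}\lesssim\log k$. These terms are therefore bounded by
$$
C(1+M)^3\varepsilon^2(\log k)^3\Big(\frac{\langle\xi\rangle}k\Big)^{2\nu-2}\langle\xi\rangle^2E=o(1)(1+M)^3\omega .
$$

(iv) {\em The remaining terms.} The source $2zQ^2\varphi e^{-i\theta}$ contributes $O(1)$, because $d/|\xi^2-k^2|\lesssim\langle\xi\rangle^2/k^2$. By Lemma \ref{near} and the bound $\delta_0=O(|z|\rho^{-1/2})$ from its proof, the terms $\chi\delta(Q+z\varphi e^{i\theta}+v^\flat)$ and $\chi F\cdot Y$ contribute $o(1)(1+M)$. The errors from removing $\chi$ in the explicit terms are $O(e^{-X})$.

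Choosing $\xi_0$ and $\Lambda$ large and $\epsilon$ small, we obtain
$$
M\le C+0.98M+o(1)(1+M)^3 .
$$
Continuity in $R$ gives $M(k-1)\lesssim1$. Letting $\xi\to k_j$, we find $|\widehat N_j(k_j)|\lesssim\varepsilon k^2h$ for $j=-1,2$. This is the upper bound on $\cD_c$. For complex parameters, $M$ is the larger of the suprema for $v$ and $\bar v$.

{\em Step 2: the limit.} Let $p\in\cD$ and $c_\nu=2\pi/\Gamma(\nu)$. For $j=\pm1,\pm2$ and $0<\sigma<1-1/k$, put
$$
V_j(\sigma)=\frac{\widehat U_j(k\sigma)}{c_\nu\varepsilon E(k\sigma)} .
$$
By Step 1, $|V_j|\lesssim1/(1-\sigma)$. Take $R=k-1$ in (i), where $\epsilon$ is arbitrary. Then (i), (iii), (iv) and (\ref{kernel}) give
\begin{equation}\label{volt}
\frac{\widehat N_j(k\sigma)}{c_\nu\varepsilon k^2E(k\sigma)}=\int_0^{\min(\sigma,1-1/k)}(\sigma-\sigma')\big(4V_j+2\bar V_{-j}\big)(\sigma')\,d\sigma'+o(1),
\end{equation}
uniformly for $\sigma\le1$ bounded away from $0$. The integrand is uniformly bounded. For $\sigma<1-1/k$, the left side equals $(\sigma^2-K_j/k^2)V_j$.

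Along subsequences, the $V_j$ therefore converge locally uniformly on $(0,1)$ to a solution of
$$
\Big(\sigma^2-\frac{j(j-1)}2\Big)V_j=\int_0^\sigma(\sigma-\sigma')\big(4V_j+2\bar V_{-j}\big)\,d\sigma' .
$$
By Step 1, $V_1-\sigma^{\nu-1}$, $V_{-1}$ and $V_{\pm2}$ are $O(\sigma^q)$ near $0$. Such a solution is unique. Near $0$ this follows from $6<(q+1)(q+2)$, and on the rest of $(0,1)$ it follows from Gronwall's inequality. Hence $V_{\pm2}=0$.

The remaining pair is given by the series
$$
V_1=\sum_{l\ge0}\alpha_l\sigma^{\nu-1+2l},\qquad V_{-1}=-\sum_{l\ge1}\beta_l\sigma^{\nu-1+2l}.
$$
Substitution gives $\alpha_0=1$, $\beta_1=1/2$, and, for $l\ge1$,
$$
\alpha_l=-\frac{2\beta_l}{\nu_l-4},\qquad\beta_{l+1}=\frac{(\nu_l-2)(\nu_l-6)}{\nu_l(\nu_l-4)}\,\beta_l .
$$
Thus $\beta_l\to\Theta$. The series converge on $(0,1)$, and $(\sigma^2-1)V_{-1}\to\Theta$ as $\sigma\to1$. Dominated convergence in (\ref{volt}) yields
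$$
\widehat N_{-1}(k)=(c_\nu\Theta+o(1))zk^{\nu+1}h,\qquad\widehat N_2(k_2)=o(zk^{\nu+1}h).
$$
The argument applies to any sequence of parameters in $\cD$, so the convergence is uniform. Multiplication by $i/(2k_j)$ completes the proof.
\end{proof}

To prove Theorem \ref{T2}, we place a small unstable soliton far away from a given solution.

\begin{proof}[Proof of Theorem \ref{T2} and Corollary \ref{C1}]
Fix rational numbers $s$ and $\alpha$ with $s_*<s\le r$ and $0\le\alpha<s-s_*$. For an integer $M\ge2$, let $\mathcal O_M$ be the set of data in $\mathcal B$ such that
$$
\|\psi(t)\|_{H^s}>M(\log t)^\alpha\quad\mbox{for some }t>M .
$$
This set is open, by continuous dependence. We show that it is dense.

Let $\psi_0\in\mathcal B\cap H^\infty$, with global solution $\psi^{(0)}$, and let $r'\ge\max(2,s)$ be any integer. Choose $a\in(s_*,s-\alpha)$ and $b=r'+1$. Let $\psi$ be the solution of Theorem \ref{T1} with regularity $r'$. For a small $\epsilon>0$ and $\epsilon\rho\in(2\pi/L)\mathbb N$, the function
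$$
\psi^{(1)}(t,x,y)=\epsilon\,\psi(\epsilon^2t,\epsilon x,\epsilon y)
$$
solves (\ref{NLS}) on $\R\times\T_L$ for $0\le t\le T'=T/\epsilon^2$. As $\rho\to\infty$ with $\epsilon$ fixed,
$$
\|\psi^{(1)}(0)\|_{H^{r'}}\le C\epsilon^{1/2}+o(1),\qquad\|\psi^{(1)}(T')\|_{H^s}\ge c_\epsilon\rho^{s-a},\qquad\log T'\sim\sqrt2\pi\rho .
$$
Since $s-a>\alpha$, we can fix $\rho$ so large that $T'>M$ and $\|\psi^{(1)}(T')\|_{H^s}>2M(\log T')^\alpha$.

The sum $\psi^{(0)}(t,x,y)+\psi^{(1)}(t,x-x_0,y)$ solves (\ref{NLS}) up to an error that tends to zero in $C([0,T'];H^{r'})$ as $x_0\to\infty$. By Gronwall's inequality, its distance in this space from the exact solution with the same initial data also tends to zero. The two summands become orthogonal in $H^s$. So these data belong to $\mathcal O_M$ for large $x_0$, and they lie within $O(\epsilon^{1/2})$ of $\psi_0$ in $H^{r'}$. This proves density.

By Baire's theorem, the intersection of the sets $\mathcal O_M$ over all $M$, $s$ and $\alpha$ is a dense $G_\delta$ subset of $\mathcal B$. Monotonicity in $s$ and $\alpha$ extends (\ref{growth}) to real exponents.

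For Corollary \ref{C1}, choose an integer $l$ with $2L/l<\epsilon_0^2$. Then $Q$ belongs to $\mathcal B$ on $\R\times\T_{L/l}$. Apply Theorem \ref{T2} there with $r=\infty$, and regard the solutions as $L$-periodic.
\end{proof}

\section{Conclusion}

The short-wave instability of the line soliton survives nonlinear frequency shifts that are exponentially larger than its growth rate. It carries enough mass to short waves to make the $H^1$ norm arbitrarily large. Solitons of arbitrarily small mass are unstable in the same way, and this forces unbounded growth for generic small solutions on the cylinder. The time needed is exponentially long in $\rho$, which is consistent with the observation of long-lived solitons in narrow tanks.

The exponent $s_*$ marks the amplitude $z\sim\rho^{-s_*}$ at which the nonlinear terms enter the limiting Volterra equation. Reaching $0<s\le s_*$ would require a lower bound on the radiation in this nonlinear regime. We do not know whether the soliton eventually disintegrates completely, or whether logarithmic growth is the fastest possible in $H^1$ for data of small mass.

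\end{document}
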